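\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\Nm}{\mathfrak N}\newcommand{\MM}{\mathcal M}\newcommand{\CC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}

\title[Quadratic points on toric del Pezzo surfaces]{Counting quadratic points on a singular cubic surface and on toric quartic del Pezzo surfaces}
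\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count points of bounded height over all quadratic fields at once. For the cubic surface $x_0^3=x_1x_2x_3$, we obtain an asymptotic formula with a power-saving error term. For every split toric del Pezzo surface of degree at least four, singular or not, we prove the linear growth conjecture of Batyrev and Manin for the Hilbert scheme of two points. The proofs combine universal torsors with the geometry of numbers and with a fourth moment bound for class group $L$-functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S\subseteq\PP^3_\Q$ be the toric cubic surface
\[x_0^3=x_1x_2x_3,\]
and let $U=S\cap\{x_0\ne0\}$ be the complement of its lines. For each number field $K$, Frei \cite{Frei} used a universal torsor to show that $U(K)$ contains $c_KB(\log B)^6+O_K(B(\log B)^5)$ points of Weil height at most $B$. This is Manin's conjecture for $S$ over $K$; see also \cite{BT,BT2}, and \cite{HBM,Sal} for $K=\Q$.

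Here we let the field vary. A point $x\in U(\overline\Q)$ is \emph{quadratic} if $[\Q(x):\Q]=2$. We write $H(x)$ for its Weil height relative to $\Q(x)$ and put
\[N(B):=|\{x\in U(\overline\Q)\mid x\text{ quadratic},\ H(x)\le B\}|.\]
Results for a fixed field say little about $N(B)$, because the discriminants that occur can exceed $B$.

This problem is again a case of Manin's conjecture. If $X$ is a del Pezzo surface with at worst du Val singularities and $\tilde X$ is its minimal desingularization, then $\Hilb^2\tilde X$ is a smooth weak Fano fourfold. A conjugate pair of points is a rational point on it, and the anticanonical height of $X$ induces an anticanonical height there. Batyrev and Manin \cite{BM} predict that a dense open subset has $O(B^{1+\ep})$ points of height at most $B$. Closed subsets may have many more.

Schmidt \cite{Sch} counted quadratic points on projective spaces. Le Rudulier \cite{LR} made the connection with Hilbert schemes and proved the thin set version of Manin's conjecture for $\Hilb^2\PP^2$ and $\Hilb^2(\PP^1\times\PP^1)$. Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR} did the same for a family of non-split quadrics. They propose del Pezzo surfaces of smaller degree, including singular quartic and cubic ones, as the next cases. Gubela and Lyczak \cite{GL} treated the symmetric square of a non-normal cubic surface. The normal surfaces in these works all have degree at least $8$. We prove the following results.

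\begin{maintheorem}\label{thm1}
For every $\ep>0$ and $B\ge1$, we have
\[N(B)=cB^{3/2}+O_\ep(B^{10/9+\ep}),\]
with the constant $c>0$ given in \eqref{const}. The quadratic points for which no ratio of two coordinates is rational contribute $O_\ep(B^{10/9+\ep})$.
\end{maintheorem}

\begin{maintheorem}\label{thm2}
Let $X$ be a split toric del Pezzo surface over $\Q$ of degree at least $4$, with at worst du Val singularities. There is a dense open subset of $\Hilb^2\tilde X$ that has $O_\ep(B^{1+\ep})$ rational points of anticanonical height at most $B$, for every $\ep>0$.
\end{maintheorem}

There are sixteen split toric del Pezzo surfaces with such singularities. Theorem \ref{thm2} gives the conjectured exponent for fifteen of them, and $S$ is the sixteenth. We do not prove Manin's asymptotic formula on these open subsets, and for $S$ our exponent $10/9$ falls short of the expected value $1$.

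The torsor describes a point by several ideals whose classes satisfy two relations. If two suitable products of these ideals have norm larger than the square root of the discriminant, lattice point counting in the field suffices. If the discriminant is large, we eliminate the field and count solutions of three congruences over $\Z$ instead. For one quartic surface a range remains between these regimes. There we use characters of the class group and a bound of Lindel\"of strength for their fourth moment, averaged over the field (Proposition \ref{fourth}).

\subsection{The leading constant}
The main term in Theorem \ref{thm1} comes from the conics $x_i=qx_0$ with $q\in\Q^\times$. Let $v$ be a place of $\Q$, let $R>0$, and let $f=aX^2+bX+c$ have roots $t,t'$. We put
\[m_v(f;R):=|a|_v\max\{|t|_v,R\}\max\{|t'|_v,R\}.\]
This equals $\max\{|a|_vR^2,|b|_vR,|c|_v\}$ if $v$ is finite, and has the same order of magnitude if $v=\infty$. For $q\in\Q^\times$, let
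\begin{gather*}
R_v:=\max\{|q|_v,|q|_v^{-1/2}\},\qquad R_v':=(|q|_vR_v)^{-1},\\
H_{q,v}(f):=m_v(f;R_v)\,m_v(f;R'_v).
\end{gather*}
Then
\begin{equation}\label{const}
c:=6\sum_{q\in\Q^\times}c(q),\qquad
c(q):=\frac12\Vol\{f\in\R^3\mid H_{q,\infty}(f)\le1\}\prod_p\int_{\Z_p^3\setminus p\Z_p^3}\frac{df}{H_{q,p}(f)^{3/2}}.
\end{equation}
The number $c(q)$ is the leading constant for the symmetric square of one conic. Thus $c$ is a sum over fibres of the kind described in \cite{BT2}. We show in Section \ref{special} that the sum converges.

\subsection{More notation}
Throughout, $K\subseteq\mathbb C$ is a quadratic field of discriminant $\Delta$. A bar denotes its conjugation and $\Nm$ the norm of ideals. For $\beta\in K^\times$, we put $\sigma(\beta):=\log|\beta/\bar\beta|$, which is $0$ if $K$ is imaginary. The \emph{content} of an integral ideal is the largest rational integer dividing it, and the ideal is \emph{primitive} if its content is $1$.

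Let $h_n$ be the order of the $n$-torsion of the class group. Genus theory and the theorem of Davenport and Heilbronn \cite{DH} give
\begin{equation}\label{tors}
h_2\ll|\Delta|^\ep,\qquad \sum_{|\Delta|\le Y}h_3\ll Y.
\end{equation}
The triple $(i,j,l)$ is always a cyclic permutation of $(1,2,3)$. Implicit constants may depend on $\ep$, whose value may change from line to line. We use the divisor bound freely. We also use that only $O(B^\ep)$ integers up to $B$ are composed of the primes dividing a given integer of size $B^{O(1)}$.

\section{Passing to a universal torsor}

\subsection{Parametrization}
Let $\TT=\mathbb G_m^3/\mathbb G_m$, with coordinates $(y_1:y_2:y_3)$. Its characters $y^m$ are indexed by $M=\{m\in\Z^3\mid m_1+m_2+m_3=0\}$. The dual lattice is $M^\vee=\Z^3/\Z(1,1,1)$. Let $v_i\in M^\vee$ be the images of the unit vectors, and let $u_i:=v_j-v_l$. A quadratic point of $\TT$ is \emph{generic} if none of the six numbers
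\begin{equation}\label{six}
y_j/y_l,\qquad y_i^2/(y_jy_l)
\end{equation}
is rational. This property is invariant under translation by $\TT(\Q)$.

Our surfaces correspond to the sixteen reflexive polygons $P\subseteq M^\vee_\R$, listed in \cite[Section 8.3]{CLS}. Let $\Sigma$ be the set of lattice points on the boundary of $P$, so that the degree is $12-|\Sigma|$. We need four polygons. For each, we fix a set $\mathcal R$ of representatives of $\Sigma$ up to sign.
\[
\begin{array}{llll}
X&\text{type}&\Sigma&\mathcal R\\\hline
S&3A_2&\pm v_1,\pm v_2,\pm v_3,\ u_1,u_2,u_3&v_1,v_2,v_3,u_1,u_2,u_3\\
X_1&4A_1&\pm v_1,\pm v_2,\pm v_3,\ \pm u_3&v_1,v_2,v_3,u_3\\
X_2&A_2+2A_1&\pm v_1,\pm v_2,\pm v_3,\ u_1,u_2&v_1,v_2,v_3,u_1,u_2\\
X_3&A_3+2A_1&\pm v_1,\ -v_2,\ v_2+nv_1\ (|n|\le2)&v_1,\ v_2+nv_1\ (|n|\le2)
\end{array}
\]
By the classification, every reflexive polygon with $|\Sigma|\le8$ lies, after a change of basis, in the polygon of $X_1$, $X_2$ or $X_3$.

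For $x\in\TT(K)$ and a place $w$ of $K$, define $\nu_w\in M_\R^\vee$ by $\langle m,\nu_w\rangle=-\log|x^m|_w$, with absolute values normalized to satisfy the product formula. Write $\nu_w=\sum_{\rho\in\Sigma}\alpha_{\rho,w}\rho$ as a nonnegative combination of two neighbouring elements of $\Sigma$, and let $\alpha_\rho:=\sum_w\alpha_{\rho,w}$. The standard anticanonical height \cite{BT,Sal} and the product formula give
\begin{equation}\label{closed}
\log H(x)=\sum_\rho\alpha_\rho,\qquad\sum_\rho\alpha_\rho\rho=0.
\end{equation}
The finite places define integral ideals $\fa_\rho$, the torsor coordinates of $x$, with
\[(x^m)=\prod_\rho\fa_\rho^{\langle m,\rho\rangle},\qquad \log\Nm\fa_\rho=\sum_{w\nmid\infty}\alpha_{\rho,w}.\]
For $S$, the map $y\mapsto(1:y_2/y_3:y_3/y_1:y_1/y_2)$ identifies $\TT$ with $U$ and $H$ with the Weil height. The numbers \eqref{six} become the ratios of the coordinates.

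Let $N^*_X(B)$ be the number of generic quadratic points with $H(x)\le B$. The sum $\sum_\rho\alpha_{\rho,w}$ is the gauge function of $P$ at $\nu_w$, so enlarging $P$ can only increase $N_X^*(B)$.

\subsection{Representatives for the orbits of $\TT(\Q)$}
Let $X$ be one of the four surfaces above. Let $\gamma=(\gamma_r)_{r\in\mathcal R}$ consist of nonnegative integers with sum $|\gamma|$, and let $\delta\ge1$ be an integer. A \emph{$(\gamma,\delta)$-system} is a field $K$ with $e^{\delta-1}<|\Delta|^{1/2}\le e^\delta$, together with primitive ideals $(\fg_r)_{r\in\mathcal R}$, subject to the following condition. There are a generic $y\in\TT(K)$ and reals $\sigma_r$, zero if $K$ is imaginary, such that
\begin{equation}\label{system}
(y^m)=\prod_r\fg_r^{\langle m,r\rangle},\qquad\sigma(y^m)=\sum_r\langle m,r\rangle\sigma_r,\qquad\log\Nm\fg_r+|\sigma_r|\le\gamma_r
\end{equation}
for all $m\in M$ and $r\in\mathcal R$.

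If $X\ne X_3$, we write $\fg_i,\gamma_i$ for the data attached to $v_i$ and $\fl_i,\lambda_i$ for those attached to $u_i$. If $u_i\notin\mathcal R$, we put $\fl_i=(1)$ and $\lambda_i=0$. A system is \emph{reduced} if $\fg_j\fg_l$ and $\bar\fl_j\fl_l$ are primitive whenever $u_i\in\mathcal R$. For $X_3$, every system counts as reduced. Let $\MM(\gamma,\delta)$ be the number of reduced systems.

Since $\fg^{-1}=\bar\fg/\Nm\fg$, a rational multiple $\beta$ of $y^m$ generates the integral ideal obtained from \eqref{system} by replacing each negative power $\fg_r^{-n}$ by $\bar\fg_r^n$. It satisfies
\begin{equation}\label{size}
|\beta|,|\bar\beta|\le e^{F(m)},\qquad\text{where }F(m):=\frac12\sum_r|\langle m,r\rangle|\gamma_r.
\end{equation}
For the characters \eqref{six}, we have $\beta\ne\bar\beta$, and therefore $\delta\le F(m)+O(1)$.

\begin{proposition}\label{reduce}
Put $\theta:=\log B-|\gamma|$. Then
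\[N_X^*(B)\ll B^\ep\max_{\gamma,\delta}\ e^{\theta/2}\MM(\gamma,\delta).\]
The maximum runs over those $\gamma,\delta$ with $\theta\ge-O(1)$ and $\delta\ll\log 2B$ that also satisfy
\begin{align}
\lambda_1+\lambda_2-\gamma_1-\gamma_2&\le2\theta+O(1)&&\text{if }X=X_2,\label{cl2}\\
\delta-\gamma_{v_2}&\le\theta/2+O(1)&&\text{if }X=X_3.\label{cl3}
\end{align}
\end{proposition}

\begin{proof}
Let $x$ be generic with $H(x)\le B$. We start with $\fg_r:=\fa_r\bar\fa_{-r}$, where $\fa_{-r}=(1)$ and $\alpha_{-r}=0$ if $-r\notin\Sigma$. The equations in \eqref{system} hold for a translate $y$ of $x$ by $\TT(\Q)$, with $\sigma_r$ a signed sum of the Archimedean $\alpha_{\pm r,w}$. Hence
\[s_r:=\log\Nm\fg_r+|\sigma_r|\le\alpha_r+\alpha_{-r}.\]
We apply the following operations as long as possible, giving priority to (a). The last two are used only if $X\ne X_3$ and $u_i\in\mathcal R$.
\begin{enumerate}[(a)]
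\item If a rational prime $p$ divides $\fg_r$, remove it.
\item If $\fp\mid\fg_j$ and $\bar\fp\mid\fg_l$, remove these factors and multiply $\fl_i$ by $\fp$.
\item If $\fp\mid\fl_j$ and $\fp\mid\fl_l$, remove these factors and multiply $\fl_i$ by $\bar\fp$.
\end{enumerate}
As $v_j-v_l=u_i=-u_j-u_l$, each operation changes $y$ by an element of $\TT(\Q)$. It lowers $\sum s_r$ by $2\log p$ in case (a), and by $\log\Nm\fp$ otherwise. We end with a reduced system for $\gamma_r:=\lceil s_r\rceil$.

The product $E$ of the primes removed in (a) satisfies $E\ll e^{\theta/2}$. Every prime dividing $\prod\Nm\fa_\rho$ divides $E\prod\Nm\fg_r$. So the system and $E$ leave $O(B^\ep)$ possibilities for the $\fa_\rho$. These determine $x$ up to units, and there are $O((\log 2B)^2)$ choices of height at most $B$.

It remains to verify \eqref{cl2} and \eqref{cl3}. Let $\theta_0:=\log B-\sum s_r$. For $X_2$, pairing \eqref{closed} with $(1,-1,0)$ gives
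\[\alpha_{u_1}+\alpha_{u_2}\le\alpha_{v_1}+\alpha_{-v_1}+\alpha_{v_2}+\alpha_{-v_2}.\]
Hence $s_{u_1}+s_{u_2}-s_{v_1}-s_{v_2}\le2\theta_0$ at the start. Operations (a) and (b) preserve this inequality, and (c) does not occur.

For $X_3$, pairing with $m=(0,1,-1)$ gives
\[\sum_{n\ne0}s_{v_2+nv_1}\le\alpha_{v_2}+\alpha_{-v_2}\le s_{v_2}+\theta_0.\]
Now \eqref{cl3} follows from $\delta\le F(m)+O(1)$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Generic points}
Both theorems rest on the following lemma, which we prove in Section \ref{mainproof}. For $X\ne X_3$, let
\[b_i:=\tfrac12(\gamma_j+\gamma_l)+\tfrac32(\lambda_j+\lambda_l)-2\delta.\]

\begin{lemma}\label{main}
Let $|\gamma|,\delta\ll\log 2B$.
\begin{enumerate}[(i)]
\item Let $r\in\mathcal R$. Suppose that $r=v_i$ and $|\det(r,r')|\le2$ for all $r'\in\mathcal R$, or that $X\ne X_3$, $r=u_i$ and $b_i\ge0$. Then
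\[\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|}(1+e^{\delta-\gamma_r}).\]
\item If $X\ne X_3$, then $\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|}(1+e^{b_i})$ for each $i$.
\item If $X=X_2$, $|\gamma|>4\delta$, and $\gamma_r<\delta$ for all $r\in\mathcal R$, then $\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|}$.
\end{enumerate}
\end{lemma}

We first show that $\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|+\theta/2}$ for the three quartic surfaces, in the range of Proposition \ref{reduce}.

For $X_3$, this follows from (i) with $r=v_2$ and from \eqref{cl3}.

For $X_1$, we use (i) if $\gamma_1\ge\delta$ or $\gamma_2\ge\delta$. Otherwise $b_3<0$, and (ii) applies.

For $X_2$, suppose first that $|\gamma|\le4\delta$. Then \eqref{cl2} gives
\[\frac{b_1+b_2}2=\frac{|\gamma|-4\delta}2+\frac{\lambda_1+\lambda_2-\gamma_1-\gamma_2}4\le\frac\theta2+O(1),\]
and (ii) suffices. Now let $|\gamma|>4\delta$. If some $\gamma_i\ge\delta$, we use (i). If some $\lambda_i\ge\delta$, we use (i) or (ii), according to the sign of $b_i$. The remaining case is (iii).

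Proposition \ref{reduce} now gives $N^*_X(B)\ll B^{1+\ep}$ for $X_1,X_2,X_3$, and hence for every $X$ of degree at least $4$. Consider the open subset of $\Hilb^2\tilde X$ of pairs of points of $\TT$ that are separated by each character in \eqref{six}. Its rational points are conjugate pairs of generic points or pairs of points in $\TT(\Q)$. A pair of the second kind with height at most $B$ is determined, up to signs, by $2|\Sigma|$ positive integers with product at most $B$. There are $O(B^{1+\ep})$ of these. This proves Theorem \ref{thm2}.

Now let $X=S$. If some $b_i<0$, then (ii) gives $\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|}$. Otherwise, (i) applies to every $u_i$. Since
\[\sum_{i=1}^3\bigl(b_i+2(\delta-\lambda_i)\bigr)=|\gamma|,\]
one of the numbers $b_i$, $\delta-\lambda_i$ is at most $|\gamma|/9$. Thus $\MM(\gamma,\delta)\ll B^\ep e^{10|\gamma|/9}$ in all cases, and
\begin{equation}\label{genS}
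N^*_S(B)\ll B^{10/9+\ep}.
\end{equation}

\subsection{Points on the special curves}\label{special}
Write $t_i=x_i/x_0$ on $U$, so that $t_1t_2t_3=1$. At most one $t_i$ is rational at a quadratic point. By symmetry, Theorem \ref{thm1} follows from \eqref{genS} and the next lemma.

\begin{lemma}
Among the points counted by $N(B)$, there are $\frac c3B^{3/2}+O(B^{1+\ep})$ with $t_3\in\Q$, and $O(B^{1+\ep})$ with $t_1/t_2\in\Q$.
\end{lemma}

\begin{proof}
Let $q=q_1/q_2$, in lowest terms, be the rational value of $t_3$ or of $t_1/t_2$, and let $Q:=\max\{|q_1|,|q_2|\}$. A conjugate pair of points is given by $q$ and by the primitive minimal polynomial $f=aX^2+bX+c$ of $t=t_2$, taken up to sign.

If $b=0$, then squaring the coordinates gives a point of $U(\Q)$ of the same height. Reducible polynomials with $ac\ne0$ correspond to pairs of points of $U(\Q)$. Both contribute $O(B^{1+\ep})$. So we may count all primitive $f$ with $abc\ne0$.

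\emph{The case $t_3=q$.} At each place,
\[\max\{1,|q|_v,|t|_v,|qt|_v^{-1}\}=\max\{|t|_v,R_v\}\max\{|t|_v,R_v'\}/|t|_v.\]
By the product formula, the height is $\prod_vH_{q,v}(f)$. Moreover,
\[\prod_vR_v=Q^{3/2},\qquad\prod_vR_vR'_v=1.\]

For $p\nmid q_1q_2$, we have $H_{q,p}(f)=1$. For $p\mid q_1q_2$, both factors of $H_{q,p}(f)$ depend only on the valuations of $a,b,c$, truncated at $O(v_p(q_1q_2))$. We fix these truncated valuations, in $O(Q^\ep)$ ways, and detect them and the primitivity of $f$ by M\"obius inversion. We also split the real region into $O(\log 2Q)$ pieces, according to the dyadic size of $m_\infty(f;R_\infty)/m_\infty(f;R'_\infty)$.

In each resulting term, we count points with nonzero coordinates in a diagonal lattice and a semialgebraic set of bounded complexity. After rescaling the lattice to $\Z^3$, the set lies in a centred box with sides $L_1,L_2,L_3$. The count is the volume, up to an error $O(L_1L_2+L_1L_3+L_2L_3)$. This follows from Davenport's lemma \cite{Dav} if all $L_n\gg1$. Otherwise there are no points, and the volume is itself within this error.

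We have $L_n\asymp\prod_vL_{n,v}$, where $L_{1,v},L_{2,v},L_{3,v}$ are the bounds for $|a|_v,|b|_v,|c|_v$ in the term at hand. The local bound for the height is at least each of
\[L_{2,v}L_{3,v}R_v,\qquad L_{1,v}L_{2,v}R_v^2R'_v,\qquad L_{1,v}L_{3,v}R_v^2,\]
up to a constant at $v=\infty$. If $v_p(q_1)$ is odd, then $R_p=R'_p\in p^{1/2+\Z}$ while $L_{n,p}\in p^\Z$. In that case the first two inequalities improve by a factor $p^{1/2}$. With $s(q_1)$ the squarefree part of $|q_1|$, we obtain
\[L_1L_2,\ L_2L_3\ll BQ^{-3/2}s(q_1)^{-1/2},\qquad L_1L_3\ll BQ^{-3}.\]

The M\"obius variable $d$ that detects primitivity away from $q_1q_2$ divides each side by $d$, so the sum over $d$ converges. The volumes add up to $c(q)B^{3/2}$, and the bounds above show that $c(q)\ll Q^{-3+\ep}$. The number of $\pm f$ is therefore
\[c(q)B^{3/2}+O(BQ^{-3/2+\ep}s(q_1)^{-1/2}).\]
It vanishes for $Q>B$, because the height is at least $\prod_v|ac|_vR_v^2=Q^3$. We sum over $Q\le B$, using $\sum_{n\le Y}s(n)^{-1/2}\ll Y^{1/2}\log 2Y$. Each $\pm f$ gives two points, and the first assertion follows.

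\emph{The case $t_1=qt_2$.} Now let $R_v^{-3}:=|q|_v\max\{1,|q|_v\}$. The height is $Q^2\prod_vm_v(f;R_v)^3$, and $\prod_vR_v^{-3}=Q$. We fix the values $m_p=m_p(f;R_p)$, in $O(Q^\ep)$ ways. Then $|a|_v,|b|_v,|c|_v$ are bounded by $m_v/R_v^2$, $m_v/R_v$, $m_v$, up to a constant at infinity. The product of all these bounds is $O(B/Q)$.

If $3\nmid v_p(q)$, the three bounds at $p$ lie in distinct cosets of $p^\Z$ in $p^{\Z/3}$, so rounding them down saves a factor $p$. Let $\kappa(n)$ be the product of the primes $p$ with $3\nmid v_p(n)$. Then there are $O(BQ^{-1+\ep}/\kappa(q_1q_2))$ polynomials. Since $\sum_{n\le Y}1/\kappa(n)\ll Y^{1/3+\ep}$, the sum over $q$ is $O(B)$.
\end{proof}

\section{Auxiliary results}

\subsection{Counting lattice points}
A centrally symmetric convex set of area $A$ contains $O(1+A/\det\Lambda)$ primitive vectors of a plane lattice $\Lambda$. Indeed, either all its lattice points lie on one line, or their total number is $O(A/\det\Lambda)$. Our use of this bound follows Heath-Brown's treatment of Cayley's cubic \cite{HBC}.

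\begin{lemma}\label{class}
Let $n\in\{1,2,3\}$, let $\fc$ be a fractional ideal of $K$, and let $\tau\in\R$, $A\ge0$. Consider the primitive ideals $\fa$ for which there are $\beta\in K^\times$ and $s\in\R$ with
\[(\beta)=\fa^n\fc,\qquad\sigma(\beta)=ns+\tau+O(1),\qquad\log\Nm\fa+|s|\le A.\]
Their number is $O(h_n(1+e^A|\Delta|^{-1/2}))$.
\end{lemma}

\begin{proof}
The class of $\fa$ takes at most $h_n$ values. Fix it, and write $\fa=\xi\fb^{-1}$ with $\fb$ fixed. Then $\beta$ is $\xi^n$ times a generator of $\fc\fb^{-n}$. After changing $\xi$ by a unit, this generator has $O(1)$ possible values. For each of them, $\sigma(\xi)=s+\tau'+O(1)$ with $\tau'$ fixed; if $K$ is imaginary, we may take $s=\tau'=0$. So $\xi$ is a primitive vector of $\fb$ with
\[|\xi|e^{-\tau'/2},\ |\bar\xi|e^{\tau'/2}\ll(e^A\Nm\fb)^{1/2}.\]
This region has area $O(e^A\Nm\fb)$, and $\det\fb\asymp|\Delta|^{1/2}\Nm\fb$.
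\end{proof}

\subsection{A fourth moment}
Let $\CC$ be the group of pairs $[\fa,s]$, with $\fa$ a fractional ideal and $s\in\R$, modulo the pairs $((\beta),\sigma(\beta))$. For imaginary $K$ we omit $s$, so that $\CC$ is the class group. We give $\CC$ the counting measure times Lebesgue measure. By the class number formula and Siegel's theorem, its volume $V$ satisfies
\[|\Delta|^{1/2-\ep}\ll V\ll|\Delta|^{1/2+\ep}.\]

A character of $\CC$ has the form $\chi(\fa)e^{it_\chi s}$, with $\chi$ an unramified Hecke character that is trivial on rational ideals. We put $t_\chi=0$ for imaginary $K$. The coefficients of $L(z,\chi)=\sum\lambda_\chi(n)n^{-z}$ are real and satisfy
\begin{equation}\label{hecke}
\lambda_\chi(d_1)\lambda_\chi(d_2)=\sum_{n\mid(d_1,d_2)}\Bigl(\frac\Delta n\Bigr)\lambda_\chi(d_1d_2/n^2).
\end{equation}
For $\chi\ne1$, the completed function $\Lambda(z,\chi)$ is entire and equals $\pm\Lambda(1-z,\chi)$. The second moment for a fixed field was studied by Duke, Friedlander and Iwaniec \cite{DFI}.

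Let $\Xi$ be large, let $\eta>0$ be small, and put $T:=\Xi^\eta$. We write $A\preceq A'$ if $A\ll_\eta\Xi^{C\eta}A'$ with an absolute constant $C$. The symbol $\sum_{K,\chi}$ denotes the sum over $\Xi/e<|\Delta|^{1/2}\le\Xi$ and over $\chi\ne1$ with $|t_\chi|\le T$.

\begin{proposition}\label{fourth}
For $|t|\le T$, we have $\sum_{K,\chi}|L(\frac12+it,\chi)|^4\preceq\Xi^3$.
\end{proposition}

We deduce this from the next lemma. Condition \eqref{meanzero} removes the main term that would otherwise appear.

\begin{lemma}\label{meansq}
Let $1\ll D_1,D_2\ll\Xi T^2$. Let $w$ be smooth and supported where $d_n\asymp D_n$, with $(d_1\partial_1)^a(d_2\partial_2)^bw\ll_{a,b}T^{a+b}$. Suppose that
\begin{equation}\label{meanzero}
\int_0^\infty w(y,a/y)\frac{dy}y=0\qquad\text{for all }a>0.
\end{equation}
Then
\[\sum_{K,\chi}\Bigl|\sum_{d_1,d_2}\lambda_\chi(d_1)\lambda_\chi(d_2)w(d_1,d_2)\Bigr|^2\preceq\Xi^3D_1D_2.\]
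\end{lemma}

\begin{proof}
Put $Y:=D_1D_2$, $D^*:=\max\{D_1,D_2\}$ and $\alpha(a):=\sum_{d_1d_2=|a|}w(d_1,d_2)$. It suffices to prove the bound with the inner sum replaced by $\sum_\fa\chi(\fa)\alpha(\Nm\fa)$. Indeed, by \eqref{hecke} we may then apply it to $w(nd_1,nd_2)$ and sum over $n$ by Minkowski's inequality.

\emph{Step 1: passing to all quadratic lattices.} Fix an even smooth $\psi\ge0$, nonzero and supported in $[-1,1]$. Let $D$ be a nonsquare integer, and let $(\Lambda,Q)$ run over the classes of oriented integral binary quadratic lattices of discriminant $D$, primitive or not. For $D>0$, let $\sigma(u)$ be the logarithm of the absolute ratio of the two linear factors of $Q$ at $u$. Define
\[I(D):=\sum_{\Lambda}\frac12\int_{\R/\Aut\Lambda}\Bigl|\sum_{0\ne u\in\Lambda}\alpha(Q(u))\psi\bigl(T(\tau+\sigma(u))\bigr)\Bigr|^2d\tau.\]
For $D<0$, let $I(D):=\sum_\Lambda|\Aut\Lambda|^{-1}|\sum_u\alpha(Q(u))|^2$. Ideal classes give distinct lattices. Hence Plancherel's theorem on $\CC$ bounds the sum over $\chi$ for one field by $O(VT^2I(\Delta))$.

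We enlarge the discriminant by an auxiliary prime $p\asymp T^4$, a device borrowed from the quadratic large sieve \cite{HBQ}. A sum over $\Lambda$ equals the total of the sums over its $p+1$ sublattices of index $p$, minus $p$ times the sum over $p\Lambda$. A lattice has $p+1$ superlattices of index $p$. Cauchy's inequality therefore gives
\[I(\Delta)\ll p^2\bigl(I(p^2\Delta)+I(p^4\Delta)\bigr).\]
Let $Z\in\{p\Xi,p^2\Xi\}$, so that $D^*\ll Z/T^2$. Let $W\ge0$ be smooth, supported in $\frac1{10}\le|y|\le2$, and at least $1$ on $e^{-2}\le|y|\le1$. As $I(D)\ge0$, it is enough to show that
\begin{equation}\label{goal}
\sum_{D\text{ nonsquare}}W(D/Z^2)I(D)\preceq Z^2Y.
\end{equation}

Expanding the square, $I(D)$ is the sum of $\alpha(Q(u))\overline{\alpha(Q(u'))}\,\Psi$ over the classes of triples $(\Lambda,u,u')$. Here $\Psi=1$ if $D<0$. If $D>0$, then $\Psi$ is an even smooth function of $\sigma(u)-\sigma(u')$, supported in $[-2,2]$, with $n$-th derivative $O(T^n)$.

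\emph{Step 2: proportional vectors.} Suppose that $u,u'$ are multiples of a primitive vector $u_0$, and put $a=Q(u_0)$. Then $0<|a|\ll Y\ll Z^2$. The pair $(\Lambda,u_0)$ is a form $(a,b,c)$ with $b$ taken modulo $2a$, and $O(Z^2)$ of these have $D\ll Z^2$. There are $O(Y/|a|)$ choices for $u,u'$. The total is $\preceq Z^2Y$.

\emph{Step 3: independent vectors.} Identify $\Z u+\Z u'$ with $\Z^2$. Up to orientation, a triple is a form $(a,b,c)$ together with a lattice $\Lambda\supseteq\Z^2$, of some index $k$, on which the form is integral. We have $b^2-4ac=k^2D$ and $|a|,|c|\asymp Y$. If $D>0$, then
\[\pm(\sigma(u)-\sigma(u'))=\log\biggl|\frac{b+\sqrt{b^2-4ac}}{b-\sqrt{b^2-4ac}}\biggr|.\]
For either sign of $D$, it follows that $b\ll Y$ and $k\ll Y/Z$. Each lattice has the shape
\begin{equation}\label{super}
\Lambda=n^{-1}\bigl(\Z^2+\Z(x,y)/k_0\bigr),\qquad k=n^2k_0,\quad(x:y)\in\PP^1(\Z/k_0\Z).
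\end{equation}

We may add the terms with square $D$. Indeed, given $a,c$, the divisor bound leaves $O(Z^\ep)$ choices of $b$ and $k$ for such terms. In \eqref{super}, the vector $(x,y)$ lies in the kernel modulo $k_0$ of the Gram matrix of $n^{-2}(a,b,c)$. This leaves $O(Z^\ep\gcd(a,c))$ lattices. So the added terms contribute $\preceq Y^2\ll Z^2Y$.

The integrality condition depends only on $a,b,c$ modulo $k^2$. Let $\rho_k(a,c)$ be the number of admissible pairs $(\Lambda,b\bmod k^2)$. For each $\Lambda$, the admissible $b$ form at most one coset of those for $a=c=0$, and the latter number $n^2\gcd(xy,k_0)$. Summing over \eqref{super} gives
\begin{equation}\label{rho}
\rho_k(a,c)\ll k^{1+\ep}.
\end{equation}

The weight $\Phi(b):=W((b^2-4ac)/(kZ)^2)\Psi$ has $n$-th derivative $O((TY/(kZ)^2)^n)$. Since $TY/Z^2\ll T^{-3}$, Poisson summation shows that the sum over $\Lambda$ and $b$ equals $k^{-2}\rho_k(a,c)\int\Phi$, up to a negligible error. Substituting $b=|ac|^{1/2}\beta$, we find
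\[\int\Phi=|ac|^{1/2}\int W\Bigl(\frac{|ac|(\beta^2\mp4)}{(kZ)^2}\Bigr)\Psi\,d\beta,\]
where $\Psi$ depends only on $\beta$ and the sign of $ac$. This expression and all its derivatives with respect to $\log|ac|$ are $O((kZ)^2/Y)$. By Mellin inversion, the contribution to \eqref{goal} is
\begin{equation}\label{offd}
\ll\frac{Z^2}Y\sum_{k\ll Y/Z}\max_\pm\int_\R\Bigl|\sum_{a,c>0}\alpha(a)\overline{\alpha(c)}(ac)^{i\tau}\rho_k(\pm a,\pm c)\Bigr|\frac{d\tau}{(1+|\tau|)^{10}}.
\end{equation}

Write $a=fa'$ and $c=f'c'$, with $f,f'\mid k^\infty$ and $(a'c',k)=1$. There are $O(Z^\ep)$ pairs $f,f'$. Rescaling a coordinate by a unit at the primes dividing $k$ permutes the lattices $\Lambda$. So $\rho_k$ depends on $a',c'$ only through their square classes modulo $k^2$. By \eqref{rho}, it is a combination of $O(k^\ep)$ products $\xi(a')\xi'(c')$ of real characters modulo $k^2$, with coefficients $O(k^{1+\ep})$. We claim that
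\[\sum_{a'}\alpha(fa')\xi(a')a'^{\,i\tau}=\sum_{f_1f_2=f}\ \sum_{e_1,e_2}\xi(e_1e_2)(e_1e_2)^{i\tau}w(f_1e_1,f_2e_2)\preceq(1+|\tau|)^2D^*.\]

If $\xi$ is nonprincipal, its conductor is at most $8k$. The P\'olya--Vinogradov inequality and partial summation in both variables give the bound $(1+|\tau|)^2k$, and $k\ll Y/Z\ll D^*$. If $\xi$ is principal, we replace the inner sum by $(\varphi(k)/k)^2$ times the corresponding integral, with an admissible error. That integral vanishes by \eqref{meanzero}.

The same bound holds for the sum over $c'$. Hence \eqref{offd} is
\[\preceq\frac{Z^2}Y\Bigl(\frac YZ\Bigr)^2D^{*2}=YD^{*2}\ll Z^2Y.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{fourth}]
Let $P(z_1,z_2):=z_1^2-z_2^2$, and suppose that $\Re z_n\ll1/\log\Xi$ and $|\Im z_n|\le2T$. We use the contour shift behind the approximate functional equation \cite[Theorem 5.3]{IK} in both variables. As $P$ is even in each variable, it expresses $P(z_1,z_2)\prod_n\Lambda(\frac12+z_n,\chi)$ as a signed sum of the four integrals
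\[\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}P(\zeta_1,\zeta_2)\prod_{n=1}^2\Lambda(\tfrac12+\zeta_n,\chi)e^{u_n^2}\frac{du_n}{u_n},\qquad\zeta_n=u_n\pm z_n.\]
Expand the $L$-functions as Dirichlet series, and note that
\[P(\zeta_1,\zeta_2)d_1^{-1/2-\zeta_1}d_2^{-1/2-\zeta_2}=(d_1\partial_1-d_2\partial_2)(d_1\partial_1+d_2\partial_2+1)\bigl(d_1^{-1/2-\zeta_1}d_2^{-1/2-\zeta_2}\bigr).\]
We insert a smooth dyadic partition of unity \emph{before} applying this operator. Every resulting weight satisfies \eqref{meanzero}, since $d_1\partial_1-d_2\partial_2$ is differentiation along the hyperbolas $d_1d_2=a$.

By Stirling's formula, the pieces with some $D_n>\Xi T^2$ are negligible. For the others, we move to $\Re u_n=\eta$ and truncate at $|\Im u_n|\le T$. For fixed $u_1,u_2$, the weights do not depend on $K$ or $\chi$. Lemma \ref{meansq} and Minkowski's inequality yield
\[\sum_{K,\chi}|P(z_1,z_2)L(\tfrac12+z_1,\chi)L(\tfrac12+z_2,\chi)|^2\preceq\Xi^3.\]

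Finally we apply Cauchy's formula at $z_1=z_2=it$. Let $\ell:=1/\log\Xi$. If $|t|\ge10\ell$, we use circles of radii $\ell$ and $2\ell$ about $it$. Otherwise we use circles of radii $20\ell$ and $30\ell$ about $0$. In both cases $|P|\gg\ell^2$ on the contours.
\end{proof}

\section{Proof of Lemma \ref{main}}\label{mainproof}

We may fix the integer parts of the $\sigma_r$ whenever convenient, at the cost of a factor $B^\ep$.

\subsection{Counting inside the field}
We prove (i). Choose a basis $m,m'$ of $M$ with $\langle m,r\rangle=0$ and $\langle m',r\rangle=1$. Given $K$ and the ideals $\fg_{r'}$ with $r'\ne r$, Lemma \ref{class} applied to $y^{m'}$ leaves $O(1+e^{\gamma_r-\delta})$ choices for $\fg_r$. So it suffices to show that there are
\begin{equation}\label{base}
O(B^\ep e^{\delta+|\gamma|-\gamma_r})
\end{equation}
choices for $K$ and the other ideals.

Up to inversion, $y^m$ is one of the characters \eqref{six}. Let $\beta\notin\Q$ be its multiple from \eqref{size}. Then
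\[(\beta)=\fa_1\fa_2^2\fa_3^3,\qquad\sigma(\beta)=s_1+2s_2+3s_3,\qquad\log\Nm\fa_n+|s_n|\le A_n.\]
Here $\fa_n$ is the product of the $\fg_{r'}$ with $\langle m,r'\rangle=n$ and the $\bar\fg_{r'}$ with $\langle m,r'\rangle=-n$, and $A_n$ is the sum of the corresponding $\gamma_{r'}$. By the divisor bound, we may count the tuples $(K,\fa_1,\fa_2,\fa_3)$.

Suppose that some $\fa_n$ is primitive and $A_n\ge\delta$. We choose $K$ and the other two ideals freely, and apply Lemma \ref{class} to $\fa_n$. With \eqref{tors}, this gives \eqref{base}.

This settles the case $r=u_i$. Indeed, up to conjugation, $\fa_1=\fg_j\fg_l$ and $\fa_3=\bar\fl_j\fl_l$. Both are primitive, as the system is reduced. Moreover, $b_i\ge0$ means that $A_1+3A_3\ge4\delta$.

In the case $r=v_i$, we have $\fa_3=(1)$. Removing a content $d$ from $\fa_n$ lowers $A_n$ by $2\log d$, and $\sum d^{-2}$ converges. So we may assume that $\fa_1$ and $\fa_2$ are primitive, and then that $A_1,A_2<\delta$. Write $\beta=(a+k\sqrt\Delta)/2$. Then
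\[a^2-\Delta k^2=\nu:=\pm4\Nm\fa_1\Nm\fa_2^2,\qquad0<|k|\ll e^{A_1/2+A_2-\delta}\le e^{\delta/2}.\]
Fix the two norms, the sign and $k$. The integer $a$ lies in $O(B^\ep\gcd(k,\nu))$ classes modulo $k^2$, and in two intervals of length $O(|k|e^\delta)$. This gives $O(B^\ep e^\delta\gcd(k,\nu)/|k|)$ values. Each determines $K$, and then the ideals up to $O(B^\ep)$ choices. Summing over $k$ and the norms proves \eqref{base}.

\subsection{Eliminating the field}
We prove (ii). The argument is cyclically symmetric, so let $i=1$. Put $g_n:=\Nm\fg_n$ and $l_n:=\Nm\fl_n$. After translating $y$ by $\TT(\Q)$, there is a fractional ideal $\fb$ with
\[(y_1)=\fb\fg_1\fl_3\bar\fl_2,\qquad(y_2)=\fb\fg_2\fl_1\bar\fl_3,\qquad(y_3)=\fb\fg_3\fl_2\bar\fl_1.\]
Let $r_n$ be the content of $y_n\fb^{-1}$. If $\fg$ is primitive, then the content of $\fg\fa$ divides $\Nm\fa$. Hence
\begin{equation}\label{contents}
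r_1\mid l_2l_3,\qquad r_2\mid g_2l_3,\qquad r_3\mid g_3l_2.
\end{equation}

The $z_n:=y_n/r_n$ are primitive vectors of $\fb$. They are pairwise independent because $y$ is generic. So there is a relation
\[k_1z_1+k_2z_2+k_3z_3=0\]
with nonzero integers $k_n$ that have no common factor. By primitivity of the $z_n$, the $k_n$ are pairwise coprime. Moreover,
\[|k_i|\le[\fb:\Z z_j+\Z z_l]=\frac{|z_j\bar z_l-\bar z_jz_l|}{\Nm\fb\,|\Delta|^{1/2}}.\]
By \eqref{size}, this gives $|k_i|\ll K_i:=e^{(\gamma_j+\gamma_l+\lambda_j+\lambda_l)/2+\lambda_i-\delta}$. Note that
\begin{equation}\label{KK}
K_2K_3=e^{\gamma_1+\lambda_1+b_1}.
\end{equation}

Let $C_i:=k_i^2z_i\bar z_i/\Nm\fb=\pm k_i^2g_il_jl_l/r_i^2$. The linear relation implies
\[C_2-C_3=-k_1(k_2z_1\bar z_2-k_3\bar z_1z_3)/\Nm\fb.\]
This is nonzero, since otherwise $y_1^2/(y_2y_3)$ would be rational. Both $z_1\bar y_2$ and $\bar z_1y_3$ lie in $\Nm\fb\cdot\bar\fl_1$. So the rational number $r_2r_3(C_2-C_3)/k_1$ lies in the primitive ideal $\bar\fl_1$, and is a multiple of $l_1$. Applying the same argument cyclically, we find
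\begin{align}
k_1&\mid\pm k_2^2g_2l_3r_3^2\pm k_3^2g_3l_2r_2^2\ne0,\label{c1}\\
k_2&\mid\pm k_3^2g_3r_1^2\,l_1\pm k_1^2l_3r_3^2\,g_1,\qquad
k_3\mid\pm k_2^2g_2r_1^2\,l_1\pm k_1^2l_2r_2^2\,g_1.\label{c23}
\end{align}

Fix $g_2,g_3,l_2,l_3,k_2,k_3$ and all signs. By \eqref{contents} and \eqref{c1}, there are $O(B^\ep)$ choices for $r_1,r_2,r_3,k_1$. Now \eqref{c23} confines $(g_1,l_1)$ to a lattice of determinant at least
\[|k_2k_3|\big/\bigl(\gcd(k_2,l_3r_3^2)\gcd(k_3,l_2r_2^2)\bigr).\]
The number of possible ratios $g_1/l_1$ is therefore
\begin{equation}\label{ratios}
\ll1+e^{\gamma_1+\lambda_1}\frac{\gcd(k_2,l_3r_3^2)\gcd(k_3,l_2r_2^2)}{|k_2k_3|}.
\end{equation}

Such a ratio determines $(C_1:C_2:C_3)$. The number $t=k_1z_1/(k_2z_2)$ has norm $C_1/C_2$, and $1+t$ has norm $C_3/C_2$. So $K$ is determined, and so is $y$ up to conjugation and $\TT(\Q)$. There are $O(B^\ep)$ choices for $\fg_2,\fg_3,\fl_2,\fl_3$, whose norms are fixed. Since $v_1$ and $u_1$ are independent, the valuations of $y/\bar y$ then determine the primitive ideals $\fg_1,\fl_1$ up to their ramified parts. This leaves $O(B^\ep)$ systems.

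Summing \eqref{ratios} over $k_2,k_3$ and then over $g_2,g_3,l_2,l_3$ gives
\[\MM(\gamma,\delta)\ll B^\ep e^{|\gamma|-\gamma_1-\lambda_1}(K_2K_3+e^{\gamma_1+\lambda_1}).\]
By \eqref{KK}, this is (ii).

\subsection{The intermediate range}
We prove (iii). Put $\Xi:=e^\delta$. We restrict to $Y_r\le\Nm\fg_r<2Y_r$ and $s_r\le\sigma_r<s_r+1$, where $1\le Y_r\le e^{\gamma_r}\le\Xi$. Fix nonnegative smooth functions $w$ on $(0,\infty)$ and $\psi$ on $\R$, with compact support, such that $w\ge1$ on $[1,2]$ and $\psi\ge1$ on $[-10,10]$. For $c\in\CC$, let
\[f_r(c):=\sum_{[\fa,s]=c}w(\Nm\fa/Y_r)\psi(s-s_r),\]
where $\fa$ runs over integral ideals and $\psi$ is omitted for imaginary $K$. Put $\hat f_r(\chi):=\int_\CC f_r\chi$.

By \eqref{system}, the classes $c_r=[\fg_r,\sigma_r]$ satisfy $\sum_rc_r\otimes r=0$ in $\CC\otimes M^\vee$. This relation defines a subgroup isomorphic to $\CC^3$, with coordinates $c_{v_3},c_{u_1},c_{u_2}$. Each system contributes $\gg1$ to the integral of $\prod_rf_r(c_r)$ over this subgroup. For real $K$, one sees this by varying the three free $\sigma_r$ in unit intervals. By Fourier expansion, the number of systems over $K$ is
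\begin{equation}\label{fourier}
\ll V^{-2}\sum_{\chi\in\Hom(M^\vee,\hat\CC)}\ \prod_{r\in\mathcal R}|\hat f_r(\chi_r)|,
\end{equation}
where $\chi_r$ is the image of $r$.

Let $S_{n,r}:=\sum_{\chi\ne1}|\hat f_r(\chi)|^n$. We claim that
\begin{equation}\label{moments}
\hat f_r\ll B^\ep Y_r,\qquad S_{2,r}\ll B^\ep\Xi Y_r,\qquad\sum_KS_{4,r}\ll B^\ep\Xi^3Y_r^2.
\end{equation}
The first bound is trivial.

For the second, Plancherel's theorem bounds $S_{2,r}/V$ by a multiple of the number of pairs of ideals of norm $O(Y_r)$ whose quotient has a generator $\beta$ with $\sigma(\beta)\ll1$. Let $d\ge d'$ be their contents. There are $O(B^\ep Y_r/d^2)$ choices for the first ideal. By Lemma \ref{class}, there are then $O(1)$ choices for the second for each $d'$. Summing over $d'\le d\ll Y_r^{1/2}$ gives the bound.

For the third, Mellin inversion writes $\hat f_r(\chi)$ as $Y_r^{1/2}$ times an integral of $L(\frac12+it,\chi)$ against a weight that decays rapidly in $t$ and $t_\chi$. The range $|t|,|t_\chi|\le\Xi^\eta$ is covered by Proposition \ref{fourth}. The rest is negligible by the convexity bound.

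We split \eqref{fourier} according to the number of trivial $\chi_r$, and sum over $K$. The determinants of pairs in $\mathcal R$ are $\pm1$, $\pm2$ or $\pm3$, and $\pm3$ occurs only for $u_1,u_2$.

\emph{At least two are trivial.} There are $O(h_2+h_3)$ such $\chi$. By \eqref{tors} and the trivial bound, they contribute $O(B^\ep e^{|\gamma|})$.

\emph{Exactly one, say $\chi_r$, is trivial.} Then $\chi_{r'}=\xi^{\det(r,r')}$ for some $\xi\in\hat\CC$. The map $\xi\mapsto\xi^n$ has a kernel of order $h_n$. We apply H\"older's inequality to the four other factors, and use $h_3\ll\Xi^{1+\ep}$ and \eqref{moments}. The contribution is
\[\ll B^\ep\,\Xi^{-2+1/4+3}\,Y_r\prod_{r'\ne r}Y_{r'}^{1/2}\ll B^\ep e^{|\gamma|},\]
because $|\gamma|-\gamma_r>3\delta$.

\emph{None is trivial.} In the cycle $u_1,v_2,v_1,u_2,v_3$, any two neighbours $r,r'$ form a basis of $M^\vee$. Write the summand as the product of the five factors $|\hat f_r(\chi_r)\hat f_{r'}(\chi_{r'})|^{1/2}$. H\"older's inequality with exponent $5$ bounds the sum over $\chi$ by
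\[\prod_rS_{5/2,r}^{2/5}\le\prod_rS_{2,r}^{3/10}S_{4,r}^{1/10}.\]
There are $O(\Xi^2)$ fields. A further application of H\"older's inequality, together with \eqref{moments}, gives the contribution
\[\ll B^\ep\,\Xi^{-2}\cdot\Xi\cdot\prod_r(\Xi Y_r)^{3/10}(\Xi^3Y_r^2)^{1/10}=B^\ep\,\Xi^2\prod_rY_r^{1/2}\ll B^\ep e^{|\gamma|},\]
because $|\gamma|>4\delta$. This proves Lemma \ref{main}.

\begin{thebibliography}{99}

\bibitem{BDLPR} F.~Balestrieri, K.~Destagnol, J.~Lyczak, J.~Park, and N.~Rome. Counting quadratic points on Fano varieties. arXiv:2505.17940.

\bibitem{BM} V.~V. Batyrev and Yu.~I. Manin. Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques. {\em Math. Ann.}, 286:27--43, 1990.

\bibitem{BT} V.~V. Batyrev and Y.~Tschinkel. Manin's conjecture for toric varieties. {\em J. Algebraic Geom.}, 7:15--53, 1998.

\bibitem{BT2} V.~V. Batyrev and Y.~Tschinkel. Tamagawa numbers of polarized algebraic varieties. {\em Ast\'erisque}, 251:299--340, 1998.

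\bibitem{CLS} D.~A. Cox, J.~B. Little, and H.~K. Schenck. {\em Toric varieties}. Amer. Math. Soc., 2011.

\bibitem{Dav} H.~Davenport. On a principle of Lipschitz. {\em J. London Math. Soc.}, 26:179--183, 1951. Corrigendum, 39:580, 1964.

\bibitem{DH} H.~Davenport and H.~Heilbronn. On the density of discriminants of cubic fields. II. {\em Proc. Roy. Soc. London Ser. A}, 322:405--420, 1971.

\bibitem{DFI} W.~Duke, J.~Friedlander, and H.~Iwaniec. Class group $L$-functions. {\em Duke Math. J.}, 79:1--56, 1995.

\bibitem{Frei} C.~Frei. Counting rational points over number fields on a singular cubic surface. {\em Algebra Number Theory}, 7:1451--1479, 2013.

\bibitem{GL} N.~Gubela and J.~Lyczak. The Batyrev--Tschinkel conjecture for a non-normal cubic surface and its symmetric square. arXiv:2011.14466.

\bibitem{HBQ} D.~R. Heath-Brown. A mean value estimate for real character sums. {\em Acta Arith.}, 72:235--275, 1995.

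\bibitem{HBC} D.~R. Heath-Brown. The density of rational points on Cayley's cubic surface. In {\em Proceedings of the Session in Analytic Number Theory and Diophantine Equations}, Bonner Math. Schriften 360, 2003.

\bibitem{HBM} D.~R. Heath-Brown and B.~Z. Moroz. The density of rational points on the cubic surface $X_0^3=X_1X_2X_3$. {\em Math. Proc. Cambridge Philos. Soc.}, 125:385--395, 1999.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. {\em Analytic number theory}. Amer. Math. Soc., 2004.

\bibitem{LR} C.~Le Rudulier. Points alg\'ebriques de hauteur born\'ee sur une surface. {\em Bull. Soc. Math. France}, 147:705--748, 2019.

\bibitem{Sal} P.~Salberger. Tamagawa measures on universal torsors and points of bounded height on Fano varieties. {\em Ast\'erisque}, 251:91--258, 1998.

\bibitem{Sch} W.~M. Schmidt. Northcott's theorem on heights II. The quadratic case. {\em Acta Arith.}, 70:343--375, 1995.

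\end{thebibliography}

\end{document}
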